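\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{main}{Main Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\X}{\mathfrak{X}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title{Particle-hole $L$-ensembles and the exponent in Anderson's orthogonality catastrophe}
\author{Claude}
\date{Autonomous unpublished manuscript}

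\begin{abstract}
A local potential turns the ground state of a large free Fermi gas into an almost orthogonal state. Anderson predicted that the overlap decays like a power of the size $L$ of the container, with an exponent $\gamma=\pi^{-2}\sum_j\delta_j^2$ given by the scattering phase shifts. We prove matching upper and lower bounds in every dimension $d$, for bounded, compactly supported potentials that either have one sign or are small. No symmetry is assumed. The answer depends on the container. At most Fermi energies where the two particle numbers agree, the squared overlap has order $L^{-\gamma}$ in a ball, $L^{-2\gamma}$ in a cube (up to logarithms if $d=2$), and $L^{-d\gamma}$ in a typical rectangular box.

The proof views the overlap as the probability of the empty configuration in an $L$-ensemble of particles and holes. A Riemann-Hilbert problem shows that the $L$-matrix has Cauchy form, and that near the Fermi level it is close to the elementary kernel that governs the $z$-measures.
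\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A system of $N$ free fermions can be recorded by its $N$ occupied levels, or by the particles and holes that distinguish it from a filled Fermi sea. The second description is often the one that survives as $N$ tends to infinity.

Cuenca \cite{C}, building on Borodin and Olshanski \cite{BO1,BO2}, uses this fact to solve the problem of harmonic analysis on several infinite-dimensional symmetric spaces. He exchanges particles and holes in an orthogonal polynomial ensemble and obtains an $L$-ensemble whose matrix has Cauchy form. He then studies its correlation kernel through a discrete Riemann-Hilbert problem \cite{B}. A remark in \cite{C}, credited there to Borodin and Olshanski, explains why different models produce the same limit: their $L$-matrices have the same elementary asymptotics.

In this paper we apply that idea to a model with no exact formulas, the Fermi gas with an impurity. The question, which goes back to Anderson \cite{A1,A2}, is how fast the overlap of the ground states with and without the impurity tends to zero.

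\subsection*{Two Fermi seas}

Let $\Omega\subset\R^d$ be a bounded open set and $H_\Omega=-\nabla^2$ its Dirichlet Laplacian. Let $V$ be a bounded real function with compact support in $\Omega$. Fix a Fermi energy $E>0$ that is not an eigenvalue of $H_\Omega$ or of $H_\Omega+V$. The \emph{Fermi sea} of either operator is the wedge product of its normalized eigenfunctions with eigenvalue less than $E$. We denote by $\OO_\Omega(E)$ the squared modulus of the inner product of the two Fermi seas.

We call $E$ \emph{uncrossed} if both seas have the same number $N$ of particles, and \emph{crossed} otherwise. At a crossed energy $\OO_\Omega(E)=0$. At an uncrossed energy the seas are the $N$-particle ground states, and
\[
\OO_\Omega(E)=\Big|\det\big[\langle\varphi_m,\varphi'_n\rangle\big]_{m,n=1}^N\Big|^2,
\]
where $\varphi_n$ and $\varphi_n'$ are the eigenfunctions of the two operators.

Let $S(E)$ be the scattering matrix of the pair $-\nabla^2$, $-\nabla^2+V$ on $\R^d$. Write its eigenvalues as $e^{2i\delta_j}$. We take $\delta_j\in(-\pi,0]$ if $V\geq0$, $\delta_j\in[0,\pi)$ if $V\leq0$, and $\delta_j\in(-\pi/2,\pi/2]$ if $V$ changes sign. \emph{Anderson's exponent} is
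\[
\gamma(E)=\frac1{\pi^2}\sum_j\delta_j^2 .
\]

\subsection*{The main theorem}

We consider three families of containers $\Omega_L$, each with an integer $\kappa$.
\begin{itemize}
\item The \emph{ball} $\{|x|<L\}$, with $d\geq1$ and $\kappa=1$.
\item The \emph{cube} $(-L,L)^d$, with $d\geq2$ and $\kappa=2$.
\item The \emph{random box} $\prod_{i}(-La_i,La_i)$, with $d\geq2$ and $\kappa=d$. Here $a=(a_1,\dots,a_d)$ is uniformly distributed on $[1,2]^d$.
\end{itemize}

\begin{main}
Let $I\subset(0,\infty)$ be a compact interval and let $\varepsilon,R>0$. Let $V$ be a bounded real function supported in $\{|x|\leq R\}$. Assume one of the following:
\begin{enumerate}
\item[(a)] $V\geq0$ or $V\leq0$, with no restriction on its size;
\item[(b)] $\|V\|_\infty\leq c_0$, where $c_0>0$ depends only on $d,R,I,\varepsilon$.
\end{enumerate}
There is a constant $C$ with the following property. For every large $L$, and every $E\in I$ outside a set of measure at most $\varepsilon$, either $E$ is crossed or
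\[
C^{-1}L^{-\kappa\gamma(E)}\ \leq\ \OO_{\Omega_L}(E)\ \leq\ C\,L^{-\kappa\gamma(E)} .
\]
In case (b) the first alternative does not occur. For the random box, the exceptional set is a set of pairs $(a,E)$. For the cube in dimension $d=2$, the factor $C$ is replaced by $(\log L)^C$.
\end{main}

In each case, $L^{-\kappa}$ is the spacing of those levels that feel the impurity. For the random box, the estimate reads $\OO\asymp N^{-\gamma}$.

The theorem makes no claim about strong potentials that change sign. It also does not treat the overlap obtained by forcing equal particle numbers at a crossed energy. Uncrossed energies are not confined to case (b). For $V\geq0$ in cubes, the mean difference of the particle numbers converges to the mean of the spectral shift function \cite{HM}. Hence a positive proportion of $I$ is uncrossed whenever the latter mean is less than $1$.

\subsection*{Earlier work}

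Anderson derived the exponent $\gamma$ for a spherical scatterer in a ball \cite{A2}. Other derivations and the extension to general scattering matrices are due to Nozi\`eres and De Dominicis \cite{ND}, Hamann \cite{H}, and Yamada and Yosida \cite{YY}. These arguments are not rigorous. The view that the level spacing is the relevant cutoff is also familiar in physics, see for example \cite{VLG}.

The mathematical study began with K\"uttler, Otte and Spitzer \cite{KOS} and with Gebert, K\"uttler and M\"uller \cite{GKM}. The first paper gives upper and lower bounds in dimension one, with different exponents. The second gives an upper bound in every dimension. The strongest general result that we know is due to Gebert, K\"uttler, M\"uller and Otte \cite{GKMO}, see also \cite{FP}. For $V\geq0$ and almost every $E$, along subsequences, it gives
\[
\OO_{\Omega_L}(E)\leq L^{-\gamma_0(E)+o(1)},\qquad \gamma_0(E)=\frac1{\pi^2}\sum_j\big(\arcsin|\sin\delta_j|\big)^2 .
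\]
It also allows a background potential, which we do not consider. To our knowledge, the exact exponent has been found only in solvable cases, namely a point interaction \cite{G} and a one-dimensional magnetic perturbation \cite{KnOS}.

The Main Theorem decides, at uncrossed energies, whether the bound of \cite{GKMO} is sharp. In a ball, and in particular in dimension one, it is sharp exactly when all $|\delta_j|\leq\pi/2$. In a cube of dimension $d\geq2$ it is off by at least a factor of two, however weak the potential.

Several tools in the proof have a history. Differentiation in the coupling constant appears in \cite{H}, and in Widom's work on block Toeplitz determinants \cite{W}. Riemann-Hilbert problems for Fermi edge singularities appear in \cite{ND,MAB}. Inverting a Toeplitz operator with sectorial symbol is classical \cite{BS}. So is bounding a theta sum by the shortest vector of a lattice, see \cite{M}.

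\subsection*{Other results}

The Main Theorem is deduced from a deterministic estimate for an arbitrary container, Theorem \ref{thm:det}. That estimate has two further consequences.
\begin{itemize}
\item In dimension one, small potentials satisfy $\OO\asymp L^{-\gamma}$ for \emph{every} particle number, with no exceptional set, see Corollary \ref{cor:one}.
\item For a container of any shape, the decay at most uncrossed energies is no faster than a power of $L$, see Corollary \ref{cor:any}.
\end{itemize}

\subsection*{Organization of the paper}

Section \ref{sec:not} fixes notation. In Section \ref{sec:L} we introduce the $L$-ensemble, and in Section \ref{sec:RH} we find its matrix. Section \ref{sec:lim} solves the limiting Riemann-Hilbert problem. Section \ref{sec:det} contains the deterministic estimate. Section \ref{sec:reg} shows that its hypotheses hold at most energies. The Main Theorem is proved in Section \ref{sec:main}. The appendix contains an estimate for theta sums.

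\section{Notation and Terminology}\label{sec:not}

\begin{itemize}
\item Inner products are linear in the second argument. We write $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert-Schmidt and trace norms, and $\Re T=(T+T^*)/2$. Powers and logarithms are principal.

\item We write $V=WJW$, where $W=|V|^{1/2}$ and $J$ is a function with values $\pm1$. We take $J\equiv1$ if $V\geq0$, and $J\equiv-1$ if $V\leq0$. The eigenvalues and eigenfunctions of $H_\Omega$ are $E_n$ and $\varphi_n$. By the Feynman-Kac formula,
\begin{equation}\label{eq:FK}
\big\|W\,\mathbf 1(H_\Omega+\lambda V\leq s)\big\|_2^2\leq e^{s+\|V\|_\infty}\int|V|,\qquad 0\leq\lambda\leq1 .
\end{equation}

\item We put $G_\Omega(z)=W(H_\Omega-z)^{-1}W$. The same operator for the Laplacian on $\R^d$ is $G(z)$, and
\[
G_\pm=G(E\pm i0),\qquad \rho=\frac{G_+-G_-}{2\pi i}.
\]
The explicit free resolvent kernel gives, for $E\in I$ and $0<\eta\leq1$,
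\begin{equation}\label{eq:free}
\|G_\pm\|\leq C,\qquad \|\rho\|_1\leq C,\qquad \|G(E+i\eta)-G_+\|\leq C\eta .
\end{equation}
At distance $r\geq1$, this kernel and its gradient are bounded by $Cr^{-(d-1)/2}e^{-c\eta r}$.

\item We use the stationary formula $S(E)=1-2\pi i\,\Gamma J(1+G_+J)^{-1}\Gamma^*$, where $\Gamma^*\Gamma=\rho$, see \cite{Y}. It shows that the eigenvalues of $S(E)$ other than $1$ coincide, with multiplicities, with those of
\begin{equation}\label{eq:S}
(1+G_-J)(1+G_+J)^{-1}.
\end{equation}

\item $\mathcal H^p_{\rm r}$ and $\mathcal H^p_{\rm l}$ are the Hardy spaces of the right and left half-planes, with values in $L^2(\R^d)$. We identify their elements with boundary values at $z=i\eta$. The orthogonal projection onto $\mathcal H^2_{\rm r}$ is $\Pi$, and its kernel is $\mathcal H^2_{\rm l}$. For $x>0$ we put $e_x(z)=(z+x)^{-1}$.
\end{itemize}

\begin{df}\label{df:reg}
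Let $K\geq1$, $|\theta|<\pi/2$ and $0<\Delta\leq1/2$. An energy $E\in I$ is \emph{$(K,\theta,\Delta)$-regular} for $\Omega$ if it is not an eigenvalue of $H_\Omega$ and the following conditions hold.
\begin{enumerate}
\item[(R1)] For all $\eta>0$ and both signs, the operator $B=1+G_\Omega(E\pm i\eta)J$ satisfies
\[
\|B\|\leq K,\qquad \Re(e^{\mp i\theta}B)\geq K^{-1}.
\]
\item[(R2)] The same two inequalities hold for $B=1+G_\pm J$.
\item[(R3)] For $0\leq r\leq1$,
\[
\sum_{E_n\leq E+1}\frac{\|W\varphi_n\|^2}{(E_n-E)^2+r^2}\leq\frac K{r+\Delta}.
\]
\end{enumerate}
\end{df}

In Sections \ref{sec:L} to \ref{sec:det} we fix a regular energy $E$. There, the constants $C,c>0$ depend only on $K,\theta,d,V,I$. We put
\[
h_\lambda=H_\Omega+\lambda V-E,\qquad P_\lambda=\mathbf 1(h_\lambda<0),\qquad 0\leq\lambda\leq1.
\]

\section{The $L$-ensemble of particles and holes}\label{sec:L}

In this section we express the overlap through an $L$-matrix. We use two facts that will be proved in Proposition \ref{prop:A}. First, $0$ is not an eigenvalue of any $h_\lambda$. Second, $\Ran P_0$ is the graph of an operator
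\[
A=A_\lambda:\Ran P_\lambda\longrightarrow\Ran(1-P_\lambda).
\]

Choose an orthonormal eigenbasis of $h_\lambda$. Denote by $\psi_x$, $x\in\X_-$, the eigenvectors with negative eigenvalue $-x$. Denote by $\psi_y$, $y\in\X_+$, those with positive eigenvalue $y$. Levels are listed with multiplicity, and $\X_-$ is finite. Put $A(y,x)=\langle\psi_y,A\psi_x\rangle$.

Expand the Fermi sea of $h_0$ in wedge products of the $\psi$'s. The squared moduli of the coefficients define a point process on $\X_+\sqcup\X_-$. Exchange occupied and empty sites on $\X_-$, and call the result the \emph{process of particles and holes}. Its empty configuration is the Fermi sea of $h_\lambda$. Let $e^{-f(\lambda)}$ be the probability of that configuration, so that $f(0)=0$ and $f(1)=-\log\OO_\Omega(E)$.

\begin{prop}\label{prop:L}
The process of particles and holes is the $L$-ensemble with matrix
\[
\LL=\begin{bmatrix}0&A\\-A^*&0\end{bmatrix}.
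\]
In particular $e^{f(\lambda)}=\det(1+\LL)=\det(1+A^*A)$. Moreover
\begin{equation}\label{eq:fprime}
f'(\lambda)=2\Re\sum_{x\in\X_-}\sum_{y\in\X_+}\frac{\langle\psi_x,V\psi_y\rangle\,A(y,x)}{x+y}.
\end{equation}
\end{prop}

\begin{proof}
The Fermi sea of $h_0$ is proportional to $\bigwedge_x(\psi_x+A\psi_x)$. In this product, the term with holes $X$ and particles $Y$ has coefficient $\pm\det A_{Y,X}$. Its squared modulus is the principal minor of $\LL$ on $X\cup Y$. These minors add up to $\det(1+A^*A)$, which proves the first two claims.

Fix $\lambda$ and let $\iota=1+A_\lambda$, a bijection from $\Ran P_\lambda$ onto $\Ran P_0$. For $\lambda'$ near $\lambda$ we have
\[
e^{-f(\lambda')}=\det(\iota^*P_{\lambda'}\iota)/\det(\iota^*\iota).
\]
Since $\iota^*P_\lambda\iota=1$, it follows that $f'(\lambda)=-\Tr(\iota^*\dot P_\lambda\iota)$. The derivative $\dot P_\lambda$ is off-diagonal, with entries $\langle\psi_x,\dot P_\lambda\psi_y\rangle=-\langle\psi_x,V\psi_y\rangle/(x+y)$. This gives \eqref{eq:fprime}.
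\end{proof}

\section{A Riemann-Hilbert problem for the $L$-matrix}\label{sec:RH}

The matrix $A$ has no closed form. We determine it from a problem in which the residues at the hole levels are prescribed and those at the particle levels are free.

Put
\[
Y(z)=\big(1+\lambda G_\Omega(E+z)J\big)^{-1},\qquad G^\lambda(z)=W(h_\lambda-z)^{-1}W.
\]
The operator being inverted is a convex combination of $1$ and the operator $B$ in (R1). Hence, for $\eta\neq0$,
\begin{equation}\label{eq:Y}
\|Y(i\eta)\|\leq C,\qquad \Re\big(e^{i\theta\sgn\eta}\,Y(i\eta)\big)\geq c .
\end{equation}
The resolvent identity gives
\begin{equation}\label{eq:res}
W(h_\lambda-z)^{-1}=Y(z)\,W(h_0-z)^{-1},\qquad G^\lambda(z)=Y(z)\,G_\Omega(E+z).
\end{equation}
In particular $\|G^\lambda(i\eta)\|\leq C$.

Consider the Toeplitz operator $T=\Pi\,e^{i\theta\sgn\eta}\,Y(i\eta)$ on $\mathcal H^2_{\rm r}$. By \eqref{eq:Y} we have $\Re T\geq c$, so $T$ is invertible and $\|T^{-1}\|\leq C$. For $x>0$, define an operator-valued function $M(z,x)$ on the right half-plane by
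\[
M(\cdot,x)v=T^{-1}(e_xv),\qquad v\in L^2(\R^d).
\]
Put $s=\theta/\pi$, and observe that $|s|<1/2$.

\begin{prop}\label{prop:A}
For every $\lambda\in[0,1]$, the operator $h_\lambda$ is invertible and $\Ran P_0$ is the graph of the operator with entries
\begin{equation}\label{eq:A}
A(y,x)=\lambda\,(y/x)^{s}\,\big\langle W\psi_y,\ JM(y,x)W\psi_x\big\rangle .
\end{equation}
\end{prop}

\begin{proof}
Letting $\eta\to0$ in \eqref{eq:Y} shows that $1+\lambda G_\Omega(E)J$ is invertible. If $h_\lambda\psi=0$, then $W\psi$ lies in the kernel of this operator. So $W\psi=0$ and $h_0\psi=0$, whence $\psi=0$. Therefore $P_\lambda$ is analytic in $\lambda$ and has constant rank.

Let $\phi\in\Ran P_0$ and $F(z)=W(h_0-z)^{-1}\phi$. This is a rational function with poles on the negative axis. By \eqref{eq:res},
\[
Y(z)F(z)=-\sum_{x\in\X_-}\langle\psi_x,\phi\rangle\,e_x(z)W\psi_x+F_+(z),
\qquad F_+(z)=W(h_\lambda-z)^{-1}(1-P_\lambda)\phi .
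\]
Multiply this identity by $(-z)^{-s}$ and apply $\Pi$. Because $|s|<1/2$, we have
\[
z^{-s}F\in\mathcal H^2_{\rm r},\qquad (-z)^{-s}F_+\in\mathcal H^2_{\rm l},\qquad \big((-z)^{-s}-x^{-s}\big)e_xW\psi_x\in\mathcal H^2_{\rm l}.
\]
On the imaginary axis, $(-z)^{-s}z^{s}=e^{i\theta\sgn\eta}$. Consequently
\[
T(z^{-s}F)=-\sum_xx^{-s}\langle\psi_x,\phi\rangle\,e_xW\psi_x .
\]
Inverting $T$ and evaluating at $y>0$, we obtain
\[
F(y)=-\sum_x(y/x)^s\langle\psi_x,\phi\rangle\, M(y,x)W\psi_x .
\]
On the other hand, $\psi_y$ is orthogonal to $(h_\lambda-y)(h_0-y)^{-1}\phi$, where the inverse is taken on $\Ran P_0$. This says that $\langle\psi_y,\phi\rangle=-\lambda\langle W\psi_y,JF(y)\rangle$.

Thus $(1-P_\lambda)\phi=AP_\lambda\phi$, with $A$ given by \eqref{eq:A}. In particular $P_\lambda$ is injective on $\Ran P_0$. The ranks agree, so $\Ran P_0$ is the whole graph of $A$.
\end{proof}

Next we turn the sums over levels into integrals. Define the operator-valued measure
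\[
\mu=\sum_{x\in\X_-}\langle W\psi_x,\cdot\,\rangle\,W\psi_x\ \delta_x
\]
on $(0,\infty)$. Let $\Psi\in\mathcal H^1_{\rm r}$. For real $u\neq0$, the integral $\frac1{2\pi}\int\Psi(i\eta)(u-i\eta)^{-1}d\eta$ equals $\Psi(u)$ if $u>0$, and vanishes if $u<0$. Expanding in the eigenbasis of $h_\lambda$ gives
\begin{equation}\label{eq:cauchy}
\sum_{y\in\X_+}\langle W\psi_y,\Psi(y)\rangle W\psi_y=\frac1{2\pi}\int G^\lambda(i\eta)\Psi(i\eta)\,d\eta,
\qquad
\int\mu(dx)\Psi(x)=-\frac1{2\pi}\int G^\lambda(i\eta)\Psi(-i\eta)\,d\eta .
\end{equation}

\begin{cor}\label{cor:Phi}
We have $f'(\lambda)=2\lambda\Re\int\Tr\big[\Phi(x)\,\mu(dx)J\big]$, where
\begin{equation}\label{eq:Phi}
\Phi(x)=\frac1{2\pi}\int_\R G^\lambda(i\eta)\,J\,\frac{(i\eta/x)^s}{x+i\eta}\,M(i\eta,x)\,d\eta .
\end{equation}
\end{cor}

\begin{proof}
Insert \eqref{eq:A} into \eqref{eq:fprime}. Then sum over $y$ by the first formula in \eqref{eq:cauchy}, with $\Psi(z)=(z/x)^se_x(z)JM(z,x)W\psi_x$. This function lies in $\mathcal H^1_{\rm r}$, being a product of two Hardy functions of class $2$.
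\end{proof}

\begin{lem}\label{lem:mu}
The measure $\mu$ is supported in $(0,C]$, and $\Tr\mu((0,r])\leq Cr^2/(r+\Delta)$ for all $r>0$.
\end{lem}

\begin{proof}
The first claim holds because $h_\lambda\geq-C$. For $r$ bounded away from zero, the second follows from \eqref{eq:FK}.

Let $r\leq1$ and $P=\mathbf 1(-r\leq h_\lambda<0)$, so that $\Tr\mu((0,r])=\|WP\|_2^2$. By \eqref{eq:res},
\[
WP=Y(ir)\,W(h_0-ir)^{-1}(h_\lambda-ir)P .
\]
We split $(h_0-ir)^{-1}$ into its parts with $h_0\leq1$ and $h_0>1$. The first is controlled by (R3).

For the second, note that $(E_n-E+x)\langle\varphi_n,\psi_x\rangle=-\lambda\langle\varphi_n,V\psi_x\rangle$. Hence $\|\mathbf 1(h_0>1)P\|_2\leq\|W\|\,\|WP\|_2$. Altogether,
\[
\|WP\|_2\leq Cr\,(r+\Delta)^{-1/2}+Cr\,\|WP\|_2 .
\]
For small $r$, the last term is absorbed by the left-hand side.
\end{proof}

\section{The limit problem and the phase shifts}\label{sec:lim}

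Between the level spacing and energies of order one, we expect $G_\Omega(E\pm i\eta)$ to be close to the constants $G_\pm$. In this section we solve the problem with constant data. Put
\[
B_\pm=1+\lambda G_\pm J,\qquad Y_\pm=B_\pm^{-1},\qquad U=B_+B_-^{-1},
\]
\[
G^\lambda_\pm=Y_\pm G_\pm,\qquad \rho_\lambda=\frac{G^\lambda_+-G^\lambda_-}{2\pi i}.
\]
Let $T_\infty$, $M_\infty$, $\Phi_\infty$ be defined like $T$, $M$, $\Phi$, with $Y(i\eta)$ and $G^\lambda(i\eta)$ replaced by $Y_{\sgn\eta}$ and $G^\lambda_{\sgn\eta}$. By (R2), $\|T_\infty^{-1}\|\leq C$.

\begin{lem}\label{lem:D}
The operator $\beta=(2\pi i)^{-1}\log(e^{-2i\theta}U)$ is well defined. There is $\sigma\in(|s|,1/2)$, depending only on $K$ and $\theta$, such that
\begin{equation}\label{eq:power}
\|z^\beta\|\leq C\max(|z|,|z|^{-1})^\sigma,\qquad \Re z\geq0,\ z\neq0 .
\end{equation}
The operator $D=\theta+\pi\beta$ satisfies $e^{2iD}=U$ and $\|D\|_1\leq C$.

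For $\lambda=1$, the nonzero eigenvalues of $-D$ are the nonzero phase shifts $\delta_j$, taken in the interval $|\delta_j+\theta|<\pi/2$. They lie in $(-\pi,0]$ if $V\geq0$, and in $[0,\pi)$ if $V\leq0$.
\end{lem}

\begin{proof}
Let $\widetilde B_\pm=e^{\mp i\theta}B_\pm$. By (R2), these operators have norm at most $C$ and real part at least $c$. So there is $c'>0$ such that $\Re(\widetilde B_+-w\widetilde B_-)\geq c$ whenever $|\arg(-w)|\leq c'$. Also $\|U^{\pm1}\|\leq C$.

Hence the spectrum of $e^{-2i\theta}U=\widetilde B_+\widetilde B_-^{-1}$ is surrounded by a fixed contour in the sector $|\arg w|\leq\pi-c'$, and the resolvent is bounded by $C$ on this contour. Cauchy's formula defines $\beta$ and gives \eqref{eq:power}.

The holomorphic function of $U$ that defines $D$ vanishes at $1$. Thus $D$ is a bounded multiple of $U-1=2\pi i\lambda\rho JY_-$, and $\|D\|_1\leq C$. The identification of the eigenvalues follows from \eqref{eq:S}.

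Finally let $J=\pm1$ be constant, so that $B_-=B_+^*$. If $t$ is an eigenvalue of $D$, then $B_+v=e^{2it}B_-v$ for some $v\neq0$. Therefore $t\equiv\arg\langle v,B_+v\rangle$ modulo $\pi$. Both numbers are at distance less than $\pi/2$ from $\theta$, so they are equal. Since $J\Im B_+\geq0$, we get $Jt\in[0,\pi)$.
\end{proof}

Put $Q=Y_+e^{iD}$, so that $Y_\pm=Qe^{\mp iD}$. Both $Q$ and $Q^{-1}$ are bounded by $C$. Since $\lambda G_\pm^\lambda J=1-Y_\pm$, we have
\begin{equation}\label{eq:rho}
\lambda\rho_\lambda J=\frac{Y_--Y_+}{2\pi i}=\frac1\pi\,Q\sin D .
\end{equation}

\begin{prop}\label{prop:lim}
We have
\[
M_\infty(z,x)=\frac{(z/x)^\beta}{z+x}\,Q^{-1},\qquad \lambda\,\Phi_\infty(x)=\frac{QDQ^{-1}}{\pi x}.
\]
Moreover, the function $\gamma_\lambda=\pi^{-2}\Tr D^2$ satisfies $\gamma_0=0$ and, for $\lambda>0$,
\begin{equation}\label{eq:gprime}
\frac{d\gamma_\lambda}{d\lambda}=\frac2\pi\Tr\big[QDQ^{-1}\rho_\lambda J\big].
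\end{equation}
\end{prop}

\begin{proof}
The symbol of $T_\infty$ is $Q(-z)^\beta z^{-\beta}$. By \eqref{eq:power}, the proposed function $M_\infty(\cdot,x)v$ lies in $\mathcal H^2_{\rm r}$. The symbol maps it to $Q(-z/x)^\beta Q^{-1}e_xv$, which differs from $e_xv$ by an element of $\mathcal H^2_{\rm l}$. This proves the first formula.

Since $s+\beta=D/\pi$, the integrand in $\Phi_\infty(x)$ is $G^\lambda_{\sgn\eta}J\,(i\eta/x)^{D/\pi}(x+i\eta)^{-2}Q^{-1}$. Rotate both halves of the imaginary axis onto the positive axis. The result is
\[
\Phi_\infty(x)=\rho_\lambda J\int_0^\infty\frac{(y/x)^{D/\pi}}{(x+y)^2}\,dy\;Q^{-1}
=\frac1x\,\rho_\lambda J\,\frac D{\sin D}\,Q^{-1}.
\]
The integral converges because $|s|+\sigma<1$. Now \eqref{eq:rho} gives the second formula.

The operator $U-1$ is differentiable in trace norm, so $\frac d{d\lambda}\Tr D^2=-i\Tr[DU^{-1}\dot U]$. We use that $D$ is of trace class and commutes with $U$, and that $\dot B_\pm B_\pm^{-1}=(1-Y_\pm)/\lambda$. This yields
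\[
\frac d{d\lambda}\Tr D^2=-i\Tr\big[D(\dot B_+B_+^{-1}-\dot B_-B_-^{-1})\big]=2\pi\Tr[D\rho_\lambda J].
\]
By \eqref{eq:rho}, both $\Tr[D\rho_\lambda J]$ and $\Tr[QDQ^{-1}\rho_\lambda J]$ equal $(\pi\lambda)^{-1}\Tr[QD\sin D]$. This proves \eqref{eq:gprime}. Finally, $D=0$ when $\lambda=0$.
\end{proof}

\begin{rem}
Suppose that there is a single channel, with phase shift $\delta$. Replace $M$ by $M_\infty$ in \eqref{eq:A}, and the levels by their limiting density. Up to sign, the $L$-matrix becomes the kernel
\[
\frac{\sin\delta}{\pi}\cdot\frac{(y/x)^{-\delta/\pi}}{x+y}.
\]
This is the leading term, near the puncture $1$, of the kernel $\sqrt{\psi_{>1}(u)\psi_{<1}(v)}/(u-v)$ built from the functions in the main theorem of \cite{C}, with $z=z'=\delta/\pi$. For $|\delta|>\pi/2$ the kernel defines an unbounded operator. The weight $(y/x)^s$ in \eqref{eq:A} is what allows us to pass this threshold.
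\end{rem}

\section{A deterministic estimate for the overlap}\label{sec:det}

We now compare the two problems scale by scale. For $j\in\Z$ put
\[
\omega(\eta)=\|G_\Omega(E+i|\eta|)-G_+\|,\qquad
\omega_j=\Big(\int_{2^{-j}}^{2^{1-j}}\omega(\eta)^2\,\frac{d\eta}\eta\Big)^{1/2}.
\]
By (R1) and (R2), $\omega$ and all the $\omega_j$ are bounded by $C$.

\begin{thm}\label{thm:det}
Let $E$ be $(K,\theta,\Delta)$-regular for $\Omega$, and let $n=\lceil\log_2(1/\Delta)\rceil$. Put $\gamma=\pi^{-2}\sum_j\delta_j^2$, with the phase shifts chosen as in Lemma \ref{lem:D}. Then $E$ is uncrossed and
\[
\Big|\log\OO_\Omega(E)+\gamma\log\frac1\Delta\Big|\leq C\Big(1+\sum_{j=1}^n\omega_j\Big).
\]
The constant $C$ depends only on $K,\theta,d,V,I$.
\end{thm}

\begin{proof}
The energy is uncrossed by Proposition \ref{prop:A}. Write $\Sigma=1+\sum_{j=1}^n\omega_j$. Observe that
\begin{equation}\label{eq:close}
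\|Y(i\eta)-Y_{\sgn\eta}\|+\|G^\lambda(i\eta)-G^\lambda_{\sgn\eta}\|\leq C\omega(\eta).
\end{equation}
We proceed in three steps.

\medskip
\textbf{Step 1.} We replace $\Phi$ by $\Phi_\infty$. Let $2^{-l}<x\leq2^{1-l}$, and put
\[
b=\tfrac12-\sigma,\qquad g_x(\eta)=\frac{\max(|\eta|/x,\,x/|\eta|)^\sigma}{|x+i\eta|}.
\]
Then
\[
\|g_x\|_{L^2}\leq Cx^{-1/2},\qquad \|\omega g_x\|_{L^2}\leq Cx^{-1/2}\sum_{j\in\Z}2^{-b|j-l|}\omega_j .
\]
The scalar factor in \eqref{eq:Phi} is bounded by $g_x$. By \eqref{eq:power} and Proposition \ref{prop:lim}, $\|M_\infty(i\eta,x)\|\leq Cg_x(\eta)$.

Let $v$ be a unit vector. The identity $T^{-1}-T_\infty^{-1}=T^{-1}(T_\infty-T)T_\infty^{-1}$ and \eqref{eq:close} give
\[
\|M(\cdot,x)v\|_{L^2}\leq Cx^{-1/2},\qquad \|(M-M_\infty)(\cdot,x)v\|_{L^2}\leq C\|\omega g_x\|_{L^2}.
\]
In \eqref{eq:Phi}, first replace $G^\lambda$ and then $M$ by their limits. The Cauchy-Schwarz inequality yields
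\[
\|\Phi(x)-\Phi_\infty(x)\|\leq\frac Cx\sum_{j\in\Z}2^{-b|j-l|}\omega_j .
\]

By Lemma \ref{lem:mu}, the integral of $x^{-1}\Tr\mu(dx)$ over $(2^{-l},2^{1-l}]$ is at most $C\min(1,2^{n-l})$, and it vanishes for $l<-C$. After summation over $l$, the coefficient of $\omega_j$ is at most $C2^{-b\,\mathrm{dist}(j,[0,n])}$. Corollary \ref{cor:Phi} and Proposition \ref{prop:lim} therefore give
\begin{equation}\label{eq:step1}
f'(\lambda)=\frac2\pi\Re\Tr\Big[QDQ^{-1}\int\frac{\mu(dx)}x\,J\Big]+O(\Sigma).
\end{equation}

\textbf{Step 2.} We evaluate the remaining integral in operator norm. Let
\[
\Psi(x)=\frac1{x+\Delta}-\frac1{x+1},\qquad\text{so that}\qquad \int_0^\infty\Psi(x)\,dx=\log\frac1\Delta .
\]
We have $x^{-1}-\Psi(x)=\Delta x^{-1}(x+\Delta)^{-1}+(x+1)^{-1}$. By Lemma \ref{lem:mu}, the integral of this function against $\Tr\mu$ is at most $C$.

Apply the second formula in \eqref{eq:cauchy} to $\Psi$, and replace $G^\lambda(i\eta)$ by $G^\lambda_{\sgn\eta}$. The error is at most
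\[
C\int_\R\frac{\omega(\eta)\,d\eta}{|\Delta+i\eta|\,|1+i\eta|}\leq C\Sigma .
\]
Rotating the two half-axes as before, the main term equals $\rho_\lambda\int_0^\infty\Psi$. Hence
\[
\Big\|\int\frac{\mu(dx)}x-\rho_\lambda\log\frac1\Delta\Big\|\leq C\Sigma .
\]

\textbf{Step 3.} Since $\|QDQ^{-1}\|_1\leq C$, Step 2, \eqref{eq:step1} and \eqref{eq:gprime} give
\[
f'(\lambda)=\Re\frac{d\gamma_\lambda}{d\lambda}\,\log\frac1\Delta+O(\Sigma),
\]
uniformly in $\lambda\in(0,1]$. Integrate over $\lambda$. By Lidskii's theorem and Lemma \ref{lem:D}, $\gamma_1=\gamma$.
\end{proof}

\section{Regular Fermi energies}\label{sec:reg}

In this section we verify the conditions of Definition \ref{df:reg}. The first one holds for most uncrossed energies, whatever the container.

We use the weak type $(1,1)$ inequality for maximal singular integrals, in its Hilbert space valued form \cite[Ch.~II]{St}. If $\tau$ is a finite measure on $\R$ with values in a Hilbert space, then
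\begin{equation}\label{eq:weak}
\Big|\Big\{E:\ \sup_{\eta\neq0}\Big\|\int\frac{\tau(du)}{u-E-i\eta}\Big\|>t\Big\}\Big|\leq\frac{C\,|\tau|(\R)}t .
\end{equation}
Put $E^*=\max I+1$.

\begin{prop}\label{prop:R1}
Let $\varepsilon>0$, and assume (a) or (b) of the Main Theorem. There are $K$ and $\theta$, independent of $\Omega$, with the following property. Outside a subset of $I$ of measure at most $\varepsilon$, condition (R1) holds for every uncrossed $E$ in case (a), and for every $E$ in case (b). In case (b) one can take $\theta=0$.
\end{prop}

\begin{proof}
\textbf{Step 1.} Split $G_\Omega$ at the energy $E^*$. The upper part has norm at most $\|V\|_\infty$. The lower part is the Cauchy transform of a measure with values in the Hilbert-Schmidt class. By \eqref{eq:FK}, its total variation is at most $Ce^{\|V\|_\infty}\int|V|$. So \eqref{eq:weak} applies.

In case (b), with $c_0$ small enough, we conclude that $\sup_\eta\|G_\Omega(E+i\eta)\|\leq1/2$ outside a set of measure $\varepsilon$. This is (R1) with $K=2$ and $\theta=0$.

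In case (a), let $B(z)=1+G_\Omega(z)J$. Then $B(z)^{-1}=1-W(H_\Omega+V-z)^{-1}WJ$, so the same argument applies to both operators. Outside a set of measure $\varepsilon/2$,
\begin{equation}\label{eq:both}
\sup_{\eta\neq0}\|B(E+i\eta)^{\pm1}\|\leq K_1,
\end{equation}
where $K_1$ does not depend on $\Omega$. From now on let $V\geq0$. For $V\leq0$ the argument is the same, with the signs of all arguments reversed.

\medskip
\textbf{Step 2.} Let $\UU\subset\R$ be the set of uncrossed energies. We claim that $B(u)>0$ for $u\in\UU$. Otherwise $1+\lambda G_\Omega(u)$ has a kernel for some $\lambda\in(0,1]$, so $u$ is an eigenvalue of $H_\Omega+\lambda V$. The ordered eigenvalues are nondecreasing in $\lambda$. Hence one of them is below $u$ at $\lambda=0$ and at least $u$ at $\lambda=1$. This contradicts $u\in\UU$.

For $v\neq0$, the function $\arg\langle v,B(z)v\rangle$ is harmonic in the upper half-plane, with values in $[0,\pi]$. By the claim, its boundary values vanish on $\UU$. Let $p(E,\eta)$ be the Poisson integral of the indicator function of $\UU$. Then
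\begin{equation}\label{eq:sector}
0\leq\arg\langle v,B(E+i\eta)v\rangle\leq\pi\big(1-p(E,\eta)\big).
\end{equation}

\textbf{Step 3.} The set $\UU$ contains $(-\infty,-\|V\|_\infty)$, so $p(E,\eta)\geq c$ for $E\in I$ and $\eta\geq1$. Let $0<\varepsilon'<c$, and call $E\in\UU\cap I$ \emph{bad} if $p(E,\eta)<\varepsilon'$ for some $\eta>0$.

A bad point is the center of an interval of length less than $2$ in which $\UU$ has density at most $\pi\varepsilon'$. Any compact set of bad points is covered by finitely many such intervals, with overlap at most two. So the bad points have measure at most $2\pi\varepsilon'(|I|+2)$. Choose $\varepsilon'$ to make this at most $\varepsilon/2$.

Put $\theta=\pi(1-\varepsilon')/2$. Let $E\in\UU\cap I$ satisfy \eqref{eq:both} and not be bad. By \eqref{eq:sector}, the numerical range of $Z=e^{-i\theta}B(E+i\eta)$ lies in the sector $|\arg w|\leq\theta$. Therefore
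\[
Z=(\Re Z)^{1/2}(1+iZ')(\Re Z)^{1/2},\qquad \|Z'\|\leq\tan\theta .
\]
It follows that
\[
K_1^{-2}\|v\|^2\leq\|Zv\|^2\leq K_1(1+\tan\theta)^2\,\langle v,(\Re Z)v\rangle .
\]
This proves (R1) for the upper sign. The lower sign follows by taking adjoints.
\end{proof}

The next lemma controls $\omega$ on the scales above $1/L$. It will also give (R2).

\begin{lem}\label{lem:outer}
Suppose that $\Omega$ contains the ball $\{|x|<c_1L\}$, that $L$ is large, and that (R1) holds. Then
\[
\omega(\eta)\leq C\big(\eta+(L\eta)^{-1/2}\big),\qquad 0<\eta\leq1 .
\]
\end{lem}

\begin{proof}
Let $z=E+i\eta$. Let $\chi$ be a smooth cutoff on the scale $L$, equal to $1$ for $|x|\leq c_1L/4$ and supported in $|x|\leq c_1L/2$. Then
\[
G(z)-G_\Omega(z)=W(H_\Omega-z)^{-1}\cdot[-\nabla^2,\chi]\,(-\nabla^2-z)^{-1}W .
\]
The squared norm of the first factor is $\|\Im G_\Omega(z)\|/\eta\leq C/\eta$.

The commutator is a first order operator with coefficients $O(L^{-1})$, supported where $|x|\asymp L$. By the bounds for the free kernel, the second factor has Hilbert-Schmidt norm at most $CL^{-1}L^{d/2}L^{-(d-1)/2}=CL^{-1/2}$. Combine these estimates with \eqref{eq:free}.
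\end{proof}

\begin{prop}\label{prop:R3}
Let $\varepsilon>0$, and let $\Omega_L$ be a ball, a cube, or any realization of the random box. There is $K$, independent of $L$ and $a$, such that (R3) holds with $\Delta=L^{-\kappa}$ outside a subset of $I$ of measure at most $\varepsilon$. The same is true, with $\Delta=L^{-d}$, for the dilates $L\Omega_1$ of any bounded open neighborhood $\Omega_1$ of the origin.
\end{prop}

\begin{proof}
Let $\nu=\sum_{E_n\leq E^*}\|W\varphi_n\|^2\delta_{E_n}$. Its mass is at most $C$, by \eqref{eq:FK}. By the Hardy-Littlewood maximal inequality, outside a set of measure $\varepsilon/2$ the sum in (R3) is at most $C/r$ for all $r>0$. It remains to show that, outside another set of measure $\varepsilon/2$,
\begin{equation}\label{eq:gap}
\int\frac{\nu(du)}{(u-E)^2}\leq\frac C\Delta .
\end{equation}

Suppose that $\nu=\sum_{\ell\geq0}\nu_\ell$, where each $\nu_\ell$ has at most $C/\Delta$ atoms, and that
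\[
\sum_\ell(1+\ell)^2\,\nu_\ell(\R)\leq C.
\]
Remove from $I$ all points within distance $\varepsilon'\Delta(1+\ell)^{-2}$ of an atom of $\nu_\ell$, for every $\ell$. The removed set has measure at most $C\varepsilon'$. The integral of the left-hand side of \eqref{eq:gap} over the rest of $I$ is at most $C/(\varepsilon'\Delta)$. For $\varepsilon'$ small, Markov's inequality gives \eqref{eq:gap}.

For boxes and dilates, including the interval in dimension one, take $\nu_0=\nu$. There are at most $CL^d$ eigenvalues below $E^*$. For the cube, take again $\nu_0=\nu$. All eigenvalues lie in $(\pi/2L)^2\Z$, so $\nu$ has at most $CL^2$ atoms.

For the ball with $d\geq2$, let $\nu_\ell$ be the contribution of angular momentum $\ell$, and put $m=\ell+d/2-1$. The atoms of $\nu_\ell$ are the numbers $(\xi/L)^2\leq E^*$, where $\xi$ is a positive zero of the Bessel function of order $m$. There are at most $CL$ of them. The radial Dirichlet heat kernel is dominated by the free one, so
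\[
\nu_\ell(\R)\leq C(1+\ell)^{d-2}\int_0^R r\,e^{-r^2/2}I_m(r^2/2)\,dr\leq\frac{C^{\ell+1}}{\ell!},
\]
where $I_m$ is the modified Bessel function. This finishes the proof.
\end{proof}

\section{Main result: the exponent in balls, cubes and boxes}\label{sec:main}

In a box, the resolvent stays close to its infinite volume limit far below the scale $1/L$. This is the source of the larger exponents. Put $\Lambda=\log L$ for the cube in dimension two, and $\Lambda=1$ otherwise. Let $\mathbb E$ denote the average over $a$ for the random box; for the cube it has no effect.

\begin{prop}\label{prop:box}
For the cube and the random box, for large $L$ and $0<\eta\leq1$,
\[
\mathbb E\int_I\|G_{\Omega_L}(E+i\eta)-G(E+i\eta)\|_2^2\,dE\leq\frac{C\Lambda}{\eta L^{\kappa}} .
\]
\end{prop}

The proof is given in the appendix.

\begin{proof}[Proof of the Main Theorem]
Put $\Delta=L^{-\kappa}$. Apply Propositions \ref{prop:R1} and \ref{prop:R3} with $\varepsilon/3$. Outside a set of measure $2\varepsilon/3$, conditions (R1) and (R3) hold at every uncrossed energy, and at every energy in case (b).

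At such an energy, Lemma \ref{lem:outer} gives $\omega(L^{-1/2})\leq CL^{-1/4}$. So for large $L$, condition (R2) holds too, after doubling $K$. These energies are therefore regular, and Theorem \ref{thm:det} applies. In particular they are uncrossed in case (b).

By Lemma \ref{lem:D}, the number $\gamma$ in that theorem is $\gamma(E)$. In case (a) this follows from the last assertion of the lemma, and in case (b) from $\theta=0$. It remains to bound $\sum_{j=1}^n\omega_j$.

For the ball, $2^n\leq2L$. Lemma \ref{lem:outer} gives $\omega_j\leq C(2^{-j}+(2^j/L)^{1/2})$, so the sum is at most $C$.

For the cube and the random box, let $\mathcal R\subset I$ be the set of regular energies. We use Proposition \ref{prop:box}, the estimate \eqref{eq:free}, the Cauchy-Schwarz inequality, and the bound $\omega_j\leq C$ on $\mathcal R$. They give
\[
\mathbb E\int_{\mathcal R}\omega_j\,dE\leq C\Big(2^{-j}+\min\big\{1,(\Lambda\,2^j\Delta)^{1/2}\big\}\Big).
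\]
The sum of the right-hand side over $1\leq j\leq n$ is at most $C(1+\log\Lambda)$. By Markov's inequality,
\[
\sum_{j=1}^n\omega_j\leq C(1+\log\Lambda)/\varepsilon
\]
outside a further set of measure $\varepsilon/3$. Theorem \ref{thm:det} now gives the result.
\end{proof}

\begin{cor}\label{cor:any}
Let $\Omega_1$ be any bounded open neighborhood of the origin, and assume (a) or (b). There is $C$ such that, for large $L$, we have $\OO_{L\Omega_1}(E)\geq L^{-C}$ at all uncrossed $E\in I$ outside a set of measure $\varepsilon$.
\end{cor}

\begin{proof}
As in the preceding proof, these energies are regular, now with $\Delta=L^{-d}$. Apply Theorem \ref{thm:det} with the bound $\omega_j\leq C$.
\end{proof}

\begin{cor}\label{cor:one}
Let $d=1$, and let $\|V\|_\infty$ be small enough in terms of $R$ and $I$. There is $C$ with the following property. For all large $L$ and all $N$ such that $E=(\pi(N+\frac12)/2L)^2\in I$, the squared overlap of the $N$-particle ground states on $(-L,L)$ lies between $C^{-1}L^{-\gamma(E)}$ and $CL^{-\gamma(E)}$.
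\end{cor}

\begin{proof}
With $k^2=E+i\eta$ and $\Re k>0$, the resolvent kernel at $x\leq x'$ is
\[
\frac{\sin k(L+x)\,\sin k(L-x')}{k\sin2kL}.
\]
The numerator is at most $e^{2L|\Im k|}$ in modulus. Also $|\sin2kL|\geq ce^{2L|\Im k|}$. This is clear if $L|\Im k|\geq1$. Otherwise it holds because $2L\Re k=\pi(N+\frac12)+O(L^{-1})$.

Hence $\|G_\Omega(E+i\eta)\|\leq C\|V\|_\infty\leq1/2$, which gives (R1) with $\theta=0$. Condition (R2) follows from Lemma \ref{lem:outer} as before. Condition (R3), with $\Delta=1/L$, follows from the bounds $|\varphi_n|^2\leq1/L$ and $|E_n-E|\geq c|n-N-\frac12|/L$.

So $E$ is regular, and both Fermi seas have $N$ particles. We conclude as for the ball.
\end{proof}

\appendix

\section{Theta sums}

The proof of Proposition \ref{prop:box} rests on the moments of the function
\[
\Theta(\alpha)=\sum_{p,q\in\Z}e^{-c|v_{p,q}|^2},\qquad v_{p,q}=\big(q/L,\ L(q\alpha-p)\big),
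\]
where $c>0$ is a fixed constant and $L\geq2$.

\begin{lem}\label{lem:theta}
We have $\Theta\leq CL$. For $X>1/L$,
\[
\frac1X\int_X^{4X}\Theta(\alpha)^m\,d\alpha\leq
\begin{cases}C,&m=1,\\ C\log L,&m=2,\\ CL,&m=3.\end{cases}
\]
\end{lem}

\begin{proof}
The vectors $v_{p,q}$ form a lattice of covolume one. Let $r$ be the length of its shortest nonzero vector, so that $1/L\leq r\leq2$. The lattice lies on parallel lines at distance $1/r$ from each other, with spacing $r$ on each line. Hence $\Theta\leq C(1+1/r)\leq CL$, and
\[
\Theta^m\leq C+C\sum_{q\geq1,\ |v_{p,q}|\leq1}|v_{p,q}|^{-m}.
\]
Suppose that $q\geq1$ and $|v_{p,q}|\leq1$ for some $\alpha\in[X,4X]$. Then $q\leq L$ and $|q\alpha-p|\leq1/L$. Since $X>1/L$, this forces $1\leq p\leq8qX$.

The integral over $\alpha$ of a single term is at most
\[
\frac1{qL}\int_{-1}^1\Big(\frac{q^2}{L^2}+u^2\Big)^{-m/2}du .
\]
For $m=1,2,3$, the last integral is at most $C\log(2L/q)$, $CL/q$ and $C(L/q)^2$, respectively. Multiply by $8qX$ and sum over $q\leq L$.
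\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:box}]
Let $u_L(t)$ and $u(t)$ be the kernels of $e^{-(1+it)H}$ in $\Omega_L$ and in $\R^d$, where $H$ is the respective Laplacian. We evaluate them at a pair of points in the support of $V$. All bounds below are uniform in this pair. Both kernels are products of one-dimensional kernels.

\medskip
\textbf{Step 1.} For $\Im z>0$ and real $\xi$,
\[
\frac1{\xi-z}=\int_0^1e^{-\tau(\xi-z)}\,d\tau+i\int_0^\infty e^{-(1+it)(\xi-z)}\,dt .
\]
By the method of images, the first integral contributes $O(e^{-cL^2})$ to $\|G_{\Omega_L}(z)-G(z)\|_2$. We apply Plancherel's theorem in $E$ to the second integral. It then suffices to prove
\begin{equation}\label{eq:time}
\mathbb E\int_0^\infty e^{-2\eta t}\,|u_L(t)-u(t)|^2\,dt\leq\frac{C\Lambda}{\eta L^\kappa}.
\end{equation}

For $t\leq6L$, the method of images gives
\[
|u_L(t)-u(t)|^2\leq C(1+t)^{-d}e^{-cL^2/(1+t^2)}\leq CL^{-d}.
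\]
For $t\geq6L$ we have $|u(t)|^2\leq CL^{-d}$. These terms are acceptable because $\kappa\leq d$. It remains to bound $u_L(t)$ for $t\geq6L$.

\medskip
\textbf{Step 2.} The one-dimensional kernel on $(-La_i,La_i)$ is $(4La_i)^{-1}$ times a difference of two sums of the form
\[
\vartheta=\sum_{k\in\Z}e^{-\pi yk^2-i\pi\alpha_ik^2+2\pi ikw},\qquad y=\frac\pi{4L^2a_i^2},\qquad\alpha_i=ty,\qquad w\in\R .
\]
Write $|\vartheta|^2$ as a double sum over $k$ and $k'$. Fix $q=k-k'$, and apply Poisson summation in $k'$. This gives
\[
|\vartheta|^2\leq(2y)^{-1/2}\sum_{p,q}\exp\Big(-\frac\pi2\Big(yq^2+\frac{(q\alpha_i-p)^2}y\Big)\Big)\leq CL\,\Theta(\alpha_i),
\]
for a suitable absolute constant $c$ in the definition of $\Theta$. Therefore
\[
|u_L(t)|^2\leq CL^{-d}\prod_{i=1}^d\Theta(\alpha_i).
\]

\textbf{Step 3.} For the random box, the $\alpha_i$ are independent. Each has density at most $C/X$ on $[X,4X]$, where $X=\pi t/(16L^2)>1/L$. Lemma \ref{lem:theta} with $m=1$ gives $\mathbb E|u_L(t)|^2\leq CL^{-d}$. This proves \eqref{eq:time}.

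For the cube, all the $\alpha_i$ equal $\pi t/(4L^2)$. If $d=2$, then $|u_L(t)|^2\leq CL^{-2}\Theta^2$. If $d\geq3$, then $|u_L(t)|^2\leq CL^{-3}\Theta^3$, because $\Theta\leq CL$. In both cases, Lemma \ref{lem:theta} gives
\[
\int_{t_0}^{4t_0}|u_L(t)|^2\,dt\leq C\Lambda L^{-2}\,t_0,\qquad t_0\geq6L .
\]
Multiply by $e^{-2\eta t_0}$ and sum over $t_0=6L\cdot4^k$, $k\geq0$. This proves \eqref{eq:time} with $\kappa=2$.
\end{proof}

\end{document}
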